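\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\ep}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\M}{\mathbf M}
\newcommand{\kk}{\mathbf k}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Second sound in swarming by curvature control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the curvature-control, or inertial spin, model of swarming in dimension $n\ge3$. It was designed to account for the waves by which a turn spreads through a flock, but these waves are absent from its known hydrodynamic limit. We derive them rigorously from the $N$-particle system. The sensing radius $\ep$ tends to zero, the damping is weak, and the agents travel a bounded number of sensing radii while a wave crosses the domain. At every noise level in the ordered phase, for all data of finite macroscopic energy and on every time interval, we show that all limits of the mean direction and spin density are weak solutions of a system of damped wave-map type with explicit coefficients. For prepared data and slower agents, we prove convergence to the smooth solution as long as it exists. The number of neighbors need only be large compared with $\ep^{-2}\log N$. No ergodic assumption is made, and the deterministic dynamics is included. The proof combines a free energy estimate for the $N$-particle law with a closure argument based on the precession of the spherical pendulum.
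\end{abstract}

\noindent{\bf Key words:} interacting particle system, inertial spin model, hydrodynamic limit, spin wave, wave map, free energy, spherical pendulum

\medskip
\noindent{\bf AMS Subject classification:} 35Q70, 35L71, 60K35, 82C22, 82C31, 92D50

\section{Introduction}

When a flock of starlings turns, a few birds start the manoeuvre. The change of direction then crosses the group at constant speed and with little attenuation \cite{Att}. By analogy with magnets and superfluids \cite{HH}, this wave is called a spin wave, or second sound. Models in which the agents act directly on their velocity, such as the Vicsek model \cite{Vic}, do not reproduce it. This led Cavagna et al.\ \cite{Cav} to the inertial spin model, in which the agents act on the curvature of their trajectory. A planar model of this kind had been studied for fish in \cite{DM11}. Degond, Diez and Frouvelle \cite{DDF} formulated it in any dimension, under the name of particle curvature-control (PCC) model.

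A continuum description of such a system is predictive only if it follows from the particle dynamics, with coefficients expressed through the parameters of the agents. For the PCC model with normalized alignment, a formal hydrodynamic limit is carried out in \cite{DM11,DDF}. It yields the self-organized hydrodynamic (SOH) system first found for the Vicsek model in \cite{DM08}; see \cite{JXZ,JLZ} for convergence results on related kinetic equations. In that limit the curvature relaxes instantaneously, and the turning waves are lost. Three of the problems left open in \cite{DDF} are to make the passage to the fluid level rigorous, to treat non-normalized alignment, and to obtain a limit with an equation for the averaged curvature. For the last one, a modification of the particle model is suggested there.

To our knowledge, all existing derivations of spin waves from this model are formal. In \cite{Cav}, the noise is discarded, the interaction network is frozen and the phases are linearized. The continuum equations of \cite{Silent} are phenomenological, and those of \cite{YM} rely on a moment closure. The closest mathematical work is that of Benedetto, Butt\`a and Caglioti \cite{BBC}, in dimension three. They establish mean-field limits and classify the homogeneous equilibria. They then find wave-like equations through a formal zero-range limit of noiseless monokinetic solutions.

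In this paper we prove that the unmodified PCC model with non-normalized alignment has a spin-wave limit. Its unknowns are the mean direction $u\in\mathbb S^{n-1}$ and the spin density $\sigma$, an antisymmetric matrix which encodes the averaged curvature. They satisfy
\begin{equation}\label{SW}
\chi\,\partial_tu=\sigma u,\qquad
\partial_t\sigma+\gamma\sigma=\nabla\cdot\big(a\,m^2\,\nabla u\wedge u\big),\qquad \chi=\rho-(n-2)\theta .
\end{equation}
Here $\rho(x)$ is the density, $\theta$ the temperature, $m(x)$ the modulus of the equilibrium flux, $\gamma$ the damping, and $a$ a second moment of the sensing kernel. We work in the regime identified in \cite{Cav} as that of natural turns, where the wave crosses the flock at least as fast as the agents change neighbors. Accordingly, \eqref{SW} has no convection or pressure term. The regime in which agents and waves have comparable speeds is not covered.

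Two difficulties have to be overcome. First, a wave carries a free energy of order $\ep^2$ per particle, so the $N$-particle law must be controlled to this precision, uniformly as the interaction becomes local. Second, the noise is weak or absent, so no dissipation enforces local equilibrium on the fast time scale. In the field of its neighbors each agent moves like a spherical pendulum, which is integrable, and infinitely many quantities are conserved. We show that, for $n\ge3$, none of them contributes to the components of the spin which turn the flock.

Several ideas are borrowed. The scaling of the interaction is of Kac type \cite{LP}. Fluctuations are controlled by entropy as in \cite{BGL}. The conservative form of the wave map equation and its weak compactness are due to Shatah \cite{Sha}, and weak--strong uniqueness for wave maps to Struwe \cite{Str}. A dissipative counterpart of our limit, from the Doi--Onsager equation to the harmonic map heat flow, is proved in \cite{LW}. Conditioning on part of the particles to reduce correlations is used in \cite{JKR,BGK}. Entropy derivations of hyperbolic equations from Hamiltonian particles, such as \cite{OVY}, usually add noise to obtain ergodicity. This is not needed here.

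\smallskip
The contributions of this work are

\smallskip\noindent
- a derivation of \eqref{SW} from the particle system, for large data and arbitrary times, at every temperature in the ordered phase,

\smallskip\noindent
- an explicit formula for the speed of second sound,

\smallskip\noindent
- a free energy bound for the moving particles, which requires only polynomially many neighbors,

\smallskip\noindent
- a closure argument which uses no dissipation.

\smallskip
Section \ref{sec:pcc} presents the particle model and its scaling. Section \ref{sec:main} describes the equilibria and states the main results. The free energy is estimated in Section \ref{sec:free}. The spin equation is derived in Section \ref{sec:spin} and the velocity equation in Section \ref{sec:vel}. Convergence to smooth solutions is proved in Section \ref{sec:smooth}, and Section \ref{sec:concl} concludes. Two auxiliary lemmas are proved in Appendices \ref{app:A} and \ref{app:B}.

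\section{The particle curvature-control (PCC) model}\label{sec:pcc}

We recall the model, scale it, and fix the notation.

\subsection{Presentation and scaling}

Let $n\ge3$, and let $M=\{\alpha=(v,\kappa)\in\mathbb R^{2n}:|v|=1,\ v\cdot\kappa=0\}$ be the tangent bundle of the sphere. Agent $i$ has a position $X_i$ in a periodic box of side $L$ and a velocity--curvature pair $\alpha_i=(V_i,K_i)\in M$. The non-normalized PCC model \cite{DDF}, which for $n=3$ is the model of \cite{Cav}, reads
\begin{gather*}
dX_i=c_0V_i\,dt,\qquad dV_i=c_0K_i\,dt,\qquad
\mathcal J(x)=R^{-n}\sum_{l=1}^N\K\Big(\frac{x-X_l}R\Big)V_l,\\
dK_i=\big(\nu\lambda P_{V_i^\bot}\mathcal J(X_i)-\nu K_i-c_0|K_i|^2V_i\big)dt+\sqrt{2D}\,P_{V_i^\bot}dB_i .
\end{gather*}
The $B_i$ are independent Brownian motions in $\mathbb R^n$, and $P_{v^\bot}=I-v\otimes v$. We assume that $\K\in C_c^\infty(\mathbb R^n)$ is nonnegative, radial and of integral one. We set $a=\frac1{2n}\int|x|^2\K\,dx$.

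An agent oscillates about the direction of its neighbors at a frequency of order $\omega_0=(c_0\nu\lambda N/L^n)^{1/2}$. We introduce
\begin{equation}\label{dict}
\ep=\frac RL,\qquad c=\frac{c_0}{R\omega_0},\qquad\gamma=\frac{\nu}{\ep\omega_0},\qquad\theta=\frac{c_0^2D}{\nu\omega_0^2},
\end{equation}
and take $L$, $(\ep\omega_0)^{-1}$ and $\omega_0/c_0$ as units of length, time and curvature. On $\T=(\mathbb R/\mathbb Z)^n$, the system becomes
\begin{equation}\label{PCC}
\left\{\begin{aligned}
dX_i&=c\,V_i\,dt,\qquad dV_i=\ep^{-1}K_i\,dt,\\
dK_i&=\ep^{-1}\big(P_{V_i^\bot}J^\ep(X_i)-|K_i|^2V_i\big)dt-\gamma K_i\,dt+\sqrt{2\gamma\theta}\,P_{V_i^\bot}dB_i,\\
J^\ep(x)&=\frac1N\sum_{l=1}^N\K_\ep(x-X_l)V_l,
\end{aligned}\right.
\end{equation}
where $\K_\ep$ is the periodization of $\ep^{-n}\K(\cdot/\ep)$. The term $|K_i|^2V_i$ is orthogonal to $K_i$, so solutions are global. We let $\ep\to0$ along a sequence, with $N\to\infty$ and
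\begin{equation}\label{regime}
\theta>0\text{ and }\gamma\ge0\text{ fixed},\qquad 0\le c\le C\ep,\qquad\eta:=\frac{\log N}{N\ep^n}=o(\ep^2).
\end{equation}
For comparison, the scaling of \cite{DDF} corresponds to $c\sim1$ and $\gamma\sim\ep^{-1}$. Under \eqref{regime} an agent travels up to $Ct$ sensing radii in time $t$, so the network is not frozen.

\subsection{Notation}

We write $y\wedge z=y\otimes z-z\otimes y$, and use the Frobenius product $A:A'$ and norm $|A|$ for matrices. If $A$ is antisymmetric, then $(y\wedge z):A=2\,y\cdot Az$ and $|Az|^2\le\frac12|A|^2|z|^2$. Repeated coordinate indices are summed. The spin of an agent is $S=\kappa\wedge v$.

Let $d\alpha$ be the probability measure on $M$ under which $v$ is uniform and $\kappa$ is a centered Gaussian vector of $v^\bot$ with variance $\theta$ per coordinate. Densities are taken with respect to $d\alpha$ or $dx\,d\alpha$. We set
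$$\la\psi\ra=\int_M\psi\,d\alpha,\qquad\|\psi\|_M=\la\psi^2\ra^{1/2},\qquad\Ent(f|g)=\la f\log(f/g)-f+g\ra .$$
The norm $\|\cdot\|$ is that of $L^2(\T)$. A function on $M$ is called even or odd according to its parity in $\kappa$.

For $h\in\mathbb R^n$, let $\A_h$ be the derivative along the spherical pendulum flow
$$\dot v=\kappa,\qquad\dot\kappa=P_{v^\bot}h-|\kappa|^2v .$$
This flow preserves $\mathbf H_h=\frac12|\kappa|^2-h\cdot v$ and the Liouville measure, which is proportional to $\exp(|\kappa|^2/2\theta)\,d\alpha$. Denoting by $\nabla_\kappa$ the gradient in the fiber $v^\bot$, we have
\begin{equation}\label{Ah}
\A_h=\A_0+h\cdot\nabla_\kappa,\qquad\A_hS=h\wedge v,
\end{equation}
and $\A_h$ exchanges even and odd functions. In \eqref{PCC}, $\alpha_i$ is driven by the generator $\ep^{-1}\A_{J^\ep(X_i)}+\gamma\mathcal L$, where $\mathcal L=\theta\Delta_\kappa-\kappa\cdot\nabla_\kappa$.

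\section{The spin-wave model}\label{sec:main}

We first describe the ordered equilibria, which determine the coefficients of \eqref{SW}. We then state the main results.

\subsection{Equilibria}

For $s\ge0$ and a unit vector $u$, let $Z(s)=\la\exp(s\,v\cdot u)\ra$, $c_1=Z'/Z$ and $r(s)=c_1(s)/s$. Differentiating $h\mapsto Z(|h|)$ twice and using $|v|=1$, we see that the density $\exp(s\,v\cdot u)/Z(s)$ has first moment $c_1u$ and second moment $rI+(1-nr)\,u\otimes u$. Since $c_1'>0$ is the variance of $v\cdot u$, it follows that
\begin{equation}\label{ode}
s\,r'=1-nr-s^2r^2 .
\end{equation}
The next lemma is known (see \cite{DFL}). We include its short proof.

\begin{lemma}[Order parameter]\label{lem:order}
We have $r'<0$ on $(0,\infty)$, $r(0)=1/n$ and $r(\infty)=0$. Hence the equation $m=\rho\,c_1(m/\theta)$ has a positive solution if and only if $\rho>n\theta$. This solution is unique and smooth in $\rho$.
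\end{lemma}

\begin{proof}
By \eqref{ode}, $r=\frac1n-\frac{s^2}{n^2(n+2)}+O(s^4)$, so $r'<0$ for small $s>0$. At a first positive zero of $r'$ we would have $r''\ge0$, whereas \eqref{ode} gives $r''=-2r^2$ there. The limit at infinity follows from $c_1<1$. Finally, the equation for $m$ reads $r(m/\theta)=\theta/\rho$.
\end{proof}

From now on we fix a smooth probability density $\rho$ on $\T$ in the ordered phase:
$$\min_\T\rho>n\theta .$$
Let $m(x)$ be given by Lemma \ref{lem:order}, and set
$$\beta=\rho-n\theta,\qquad\chi=\beta+2\theta,\qquad b=am^2,\qquad\Lambda=\theta\big(1+\log\rho-\log Z(m/\theta)\big).$$
The local equilibrium at $x$ with direction $u$ is $\M_u=\rho(x)\exp(m(x)\,u\cdot v/\theta)/Z(m(x)/\theta)$. It satisfies
\begin{equation}\label{mom}
\la\M_u\ra=\rho,\qquad\la v\,\M_u\ra=mu,\qquad\la v\otimes v\,\M_u\ra=\Pi^{\rm eq}_u:=\theta I+\beta\,u\otimes u .
\end{equation}
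With $s=m/\theta$ and $\rho=\theta/r(s)$, equation \eqref{ode} gives $d\Lambda/ds=-\theta(r'/r+sr)=-\beta/s$. We thus have the Gibbs--Duhem relation
\begin{equation}\label{GD}
\nabla\Lambda=-(\beta/m)\nabla m .
\end{equation}

The stability of these equilibria is expressed by the following lemma, proved in Appendix \ref{app:A}. What matters is that $q<1$.

\begin{lemma}[A strict Pinsker-type inequality]\label{lem:pinsker}
There exist $q\in(0,1)$ and $C_0>0$ with the following property. For all $x\in\T$ and all integrable $f\ge0$ on $M$, writing $\varrho=\la f\ra$ and $j=\la vf\ra=|j|u$ with $|u|=1$, we have
$$\tfrac12(|j|-m)^2\le q\,\theta\,\Ent(f|\M_u)+C_0(\varrho-\rho)^2 .$$
\end{lemma}

\subsection{Spin-wave limit: main results}

Fix any $T>0$ and let $Q=(0,T)\times\T$.

\begin{definition}[Weak solution]
A weak solution of \eqref{SW} with data $(u_0,\sigma_0)$ is a pair $u\in H^1(Q;\mathbb S^{n-1})$, $\sigma\in L^2(Q;\mathfrak{so}_n)$ such that $u(0)=u_0$, $\chi\,\partial_tu=\sigma u$ almost everywhere, and
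\begin{equation}\label{weak}
\int_Q\big((\partial_t\zeta-\gamma\zeta)\,\sigma-b\,\partial_k\zeta\;\partial_ku\wedge u\big)+\int_\T\zeta(0)\,\sigma_0=0
\end{equation}
for all $\zeta\in C^1(\overline Q)$ vanishing at $t=T$.
\end{definition}

Let $u_0\in H^1(\T;\mathbb S^{n-1})$ and $\sigma_0\in L^2(\T;\mathfrak{so}_n)$. We assume that the particles are initially independent, with a common density $f^\ep_{\rm in}$ such that
\begin{equation}\label{init}
\la f^\ep_{\rm in}\ra=\rho,\qquad\int_\T\Ent(f^\ep_{\rm in}|\M_{u_0})\,dx\le C\ep^2,\qquad\ep^{-1}\la Sf^\ep_{\rm in}\ra\to\sigma_0\ \text{ in }\mathcal D'(\T).
\end{equation}
This allows arbitrary perturbations of size $\ep$ which preserve the spatial density, including those that excite fast oscillations. Every pair $(u_0,\sigma_0)$ is attained, for instance by
\begin{equation}\label{prep}
f^\ep_{\rm in}=\M_{u_0}\exp\Big(\frac{\ep\,\kappa\cdot\Omega_0v-\frac12\ep^2|\Omega_0v|^2}\theta\Big),
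\end{equation}
where $\Omega_0(x)\in\mathfrak{so}_n$ solves $\Omega_0\Pi^{\rm eq}_{u_0}+\Pi^{\rm eq}_{u_0}\Omega_0=\sigma_0$.

We observe the alignment field $J^\ep$ of \eqref{PCC} and the rescaled spin density
$$\mathcal S^\ep(t,x)=\frac1{\ep N}\sum_{i=1}^N\K_\ep(x-X_i)\,K_i\wedge V_i .$$
We regard $(J^\ep,\mathcal S^\ep)$ as a random element of $\mathcal X=L^2(Q)\times H^n(Q)'$.

\begin{theorem}[Spin-wave limit of the PCC model]\label{thm:1}
Assume \eqref{regime} and \eqref{init}. For every $T>0$, the laws of $(J^\ep,\mathcal S^\ep)$ are tight on $\mathcal X$. Every limit point is the law of a pair $(mu,\sigma)$ such that $(u,\sigma)$ is almost surely a weak solution of \eqref{SW} with data $(u_0,\sigma_0)$.
\end{theorem}

Weak solutions are not known to be unique, which is why subsequences appear. They are not needed in the next result.

\begin{theorem}[Convergence to smooth solutions]\label{thm:2}
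Let $U:\overline Q\to\mathbb S^{n-1}$ be a smooth solution of the damped wave map equation
\begin{equation}\label{WM}
\big(\chi\,\partial_t^2U+\gamma\chi\,\partial_tU-\nabla\cdot(b\nabla U)\big)\wedge U=0,
\end{equation}
and let $\Omega=\partial_tU\wedge U$. Assume \eqref{regime} and $c=o(\ep)$. Take the initial density \eqref{prep} with $u_0=U(0)$ and $\Omega_0=\Omega(0)$. Then $(J^\ep,\mathcal S^\ep)\to(mU,\chi\Omega)$ in $\mathcal X$, in probability.
\end{theorem}

\begin{remark}[Speed of second sound]
For a planar turn $U=(\cos\phi,\sin\phi,0,\dots,0)$, of any amplitude, \eqref{WM} reduces to $\chi(\partial_t^2\phi+\gamma\partial_t\phi)=\nabla\cdot(b\nabla\phi)$. Theorem \ref{thm:2} then applies for all $T$. In the units of \eqref{dict}, the wave speed $c_s$ is given by
$$c_s^2=(R\omega_0)^2\,\frac{a\,m^2}{\rho-(n-2)\theta}.$$
As $\theta\to0$ it tends to $(R\omega_0)^2a\rho$, which has the form predicted in \cite{Cav}. As $\rho\downarrow n\theta$ it vanishes like $\frac12(R\omega_0)^2a(n+2)(\rho-n\theta)$.
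\end{remark}

\begin{remark}[Deterministic dynamics]
For $\gamma=0$ the dynamics is deterministic, and $\theta$ enters only through the initial law. If moreover $c=0$, then \eqref{PCC} is a Hamiltonian system of rotors at fixed random positions.
\end{remark}

The rest of the paper proves these two theorems. Constants may depend on $n$, $\K$, $\rho$, $\theta$, $\gamma$, $T$, the constants in \eqref{regime}, the data, and the parameter $\delta$ introduced below. They never depend on $\ep$ or $N$.

\section{Free energy estimates}\label{sec:free}

In this section we show that the free energy per particle stays within $O(\ep^2)$ of its equilibrium value, and we deduce bounds on the empirical fields.

\subsection{Preliminaries: an auxiliary mollifier}

Let $\varphi$ be the multiple of $\exp(-|x|/\delta)$ with integral one. Its Fourier transform is $\hat\varphi(\xi)=(1+\delta^2|\xi|^2)^{-(n+1)/2}$. The function $\hat\K$ is in the Schwartz class, is smaller than $1$ away from the origin, and equals $1-a|\xi|^2+O(|\xi|^4)$ near it. Hence, for all small $\delta>0$,
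\begin{equation}\label{Gam}
\hat\Gamma:=\hat\K/\hat\varphi^2\le1,\qquad\hat\Gamma(\xi)=1-a_\delta|\xi|^2+O(|\xi|^4),\qquad a_\delta=a-(n+1)\delta^2>0 .
\end{equation}
We fix such a $\delta$. Let $\Gamma_\ep$ be the Fourier multiplier on $\T$ with symbol $\hat\Gamma(\ep\xi)$, $\xi\in2\pi\mathbb Z^n$. Let $\varphi_\ep$ be the periodization of $\ep^{-n}\varphi(\cdot/\ep)$. Then
\begin{equation}\label{phi}
\ep|\nabla\varphi_\ep|\le C\varphi_\ep,\qquad\|\varphi_\ep\|^2\le C\ep^{-n}.
\end{equation}

For a probability measure $\mu$ on $\T\times M$ and a function $\psi$ on $M$, we define
$$[\psi]_\mu(x)=\int\varphi_\ep(x-y)\,\psi(\alpha)\,\mu(dy,d\alpha),\qquad\varrho_\mu=[1]_\mu,\quad j_\mu=[v]_\mu,\quad\Pi_\mu=[v\otimes v]_\mu .$$
We put $u_\mu=j_\mu/|j_\mu|$, with a fixed arbitrary value where $j_\mu=0$. The potential energy of $\mu$ and the free energy of a probability density $f$ are
\begin{align*}
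\U(\mu)&=\int_\T\Big(-\tfrac12\,j_\mu\cdot\Gamma_\ep j_\mu-\Lambda\varrho_\mu+(C_0+1)(\varrho_\mu-\rho)^2+\theta\rho-\tfrac12m^2\Big)dx,\\
\F(f)&=\theta\int_\T\la f\log f\ra\,dx+\U(f).
\end{align*}
The first term of $\U$ is exactly the alignment energy $-\frac12\iint\K_\ep(x-x')\,v\cdot v'\,d\mu\,d\mu'$. The other terms depend only on the positions.

\subsection{Coercivity}

\begin{lemma}[Local free energy]\label{lem:coer}
Let $f$ be a probability density of finite entropy. There is a function $e_f\ge0$ on $\T$ such that
\begin{equation}\label{split}
\F(f)=\int_\T e_f\,dx+\frac12\int_\T j_f\cdot(1-\Gamma_\ep)j_f\,dx,
\end{equation}
where both terms are nonnegative, and such that the following hold almost everywhere.

\noindent(i) If $\psi$ is bounded, then $\big|[\psi]_f-\la\psi\M_{u_f}\ra\big|+\ep\big|\nabla[\psi]_f\big|\le C\|\psi\|_\infty\sqrt{e_f}$.

\noindent(ii) We have $[\,|\kappa|^2]_f\le C(1+e_f)$. If $\omega$ is odd and $\omega/(1+|\kappa|)$ is bounded, then
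$$\big|[\omega]_f\big|\le C\|\omega\|_M\sqrt{e_f}+C_\omega\,e_f,$$
with $C$ independent of $\omega$.

\noindent(iii) For all $A\in\mathfrak{so}_n$, we have $e_f\ge\frac12[S]_f:A-\frac12\mathrm{Tr}(A\Pi_fA^T)$.
\end{lemma}

\begin{proof}
Fix $x$ and drop the index $f$. Let $\M$ be the equilibrium at $x$ with direction $u(x)$, and let $\bar f=\int\varphi_\ep(x-y)f(y,\cdot)\,dy$. Define
$$H=\int\varphi_\ep(x-y)\,\Ent\big(f(y,\cdot)|\M\big)\,dy,\qquad e=\theta H-\tfrac12(|j|-m)^2+(C_0+1)(\varrho-\rho)^2 .$$
Since $\theta\log\M=\Lambda-\theta+m\,u\cdot v$, we have $\theta H=\theta\,\varphi_\ep*\la f\log f\ra-\Lambda\varrho-m|j|+\theta\rho$. Integration in $x$ gives \eqref{split}, whose last term is nonnegative by \eqref{Gam}. By convexity, $\Ent(\bar f|\M)\le H$. Lemma \ref{lem:pinsker} therefore yields
$$e\ge(1-q)\,\theta H+(\varrho-\rho)^2 .$$

(i) Let $d=\int\varphi_\ep(x-y)\la|f(y,\cdot)-\M|\ra\,dy$. Pinsker's inequality for measures of masses $\varrho$ and $\rho$ gives $d^2\le2(\varrho+\rho)H$. Thus $d^2\le6\rho H$ if $\varrho\le2\rho$. Otherwise, $d\le\varrho+\rho\le3(\varrho-\rho)$. In both cases $d\le C\sqrt e$. Since $\int\nabla\varphi_\ep=0$,
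$$\nabla[\psi](x)=\int\nabla\varphi_\ep(x-y)\,\la\psi\,(f(y,\cdot)-\M)\ra\,dy,$$
and (i) follows from \eqref{phi}.

(ii) Young's inequality gives $\la\psi\bar f\ra\le H+\la(\exp\psi-1)\M\ra$. The choice $\psi=|\kappa|^2/4\theta$ proves the first bound. If $\omega\neq0$ is odd, there is $s_\omega>0$ such that, for $0<s\le s_\omega$,
$$s\,|\la\omega\bar f\ra|\le H+\la(\cosh(s\omega)-1)\M\ra\le H+Cs^2\|\omega\|_M^2 .$$
We conclude by taking $s=\min(s_\omega,\sqrt H/\|\omega\|_M)$.

(iii) Let $\bar f^0(v)$ be the Gaussian average of $\bar f$ on the fiber over $v$. It has the same mass and flux as $\bar f$, and $\Ent(\bar f|\M)=\Ent(\bar f^0|\M)+\Ent(\bar f|\bar f^0)$. Lemma \ref{lem:pinsker} applied to $\bar f^0$ gives $e\ge\theta\,\Ent(\bar f|\bar f^0)$. The function $\exp((\kappa\cdot Av-\frac12|Av|^2)/\theta)$ has average one on each fiber. Hence, by Young's inequality, $e\ge\la(\kappa\cdot Av-\frac12|Av|^2)\bar f\ra$. This is (iii).
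\end{proof}

\subsection{From the $N$-particle law to a one-particle density}

The empirical measure has infinite entropy, so Lemma \ref{lem:coer} does not apply to it. We compare it with a random density obtained by conditioning.

Let $z_1,\dots,z_N\in\T\times M$ be exchangeable, with a joint density $F_N$ of finite entropy and empirical measure $\mu^N$. Define
$$\F_N=\frac\theta N\int F_N\log F_N+\E\,\U(\mu^N).$$
Let $f_l$ be the conditional density of $z_{l+1}$ given $z_1,\dots,z_l$. We put $f=f_l$, where $l$ is uniform on $\{0,\dots,N-1\}$ and independent of the particles.

\begin{lemma}[Conditioning]\label{lem:cond}
For every function $\Psi$ from $\T\times M$ to a Hilbert space, with norm $|\cdot|$,
\begin{equation}\label{samp}
\E\,\Big|\int\Psi\,d(\mu^N-f)\Big|^2\le C\,\frac{\log N}N\,\E|\Psi(z_1)|^2 .
\end{equation}
Moreover, there is a constant $C_1$ such that $\E\,\F(f)+\eta\le\F_N+C_1\eta$.
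\end{lemma}

\begin{proof}
Let $\Psi_{\rm all}$, $\Psi_{\le l}$ and $\Psi_{>l}$ be the averages of $\Psi(z_i)$ over the indicated indices. Let $\Psi_l=\int\Psi f_l$ and $B^2=\E|\Psi(z_1)|^2$. If $\sum t_i=0$, exchangeability gives
$$\E\Big|\sum_it_i\Psi(z_i)\Big|^2=\tfrac12\,\E|\Psi(z_1)-\Psi(z_2)|^2\sum_it_i^2\le2B^2\sum_it_i^2 .$$
Now $\Psi_l$ is the conditional expectation of $\Psi_{>l}$ given $z_1,\dots,z_l$. It is therefore a better mean-square approximation of $\Psi_{>l}$ than $\Psi_{\le l}$. Hence, for $l\ge1$,
$$\E|\Psi_{>l}-\Psi_l|^2\le2B^2\Big(\frac1l+\frac1{N-l}\Big),\qquad\E|\Psi_{>l}-\Psi_{\rm all}|^2\le\frac{2B^2}{N-l}.$$
For $l=0$ both left-hand sides are at most $B^2$. Averaging over $l$ proves \eqref{samp}.

By the chain rule for the entropy, $\frac1N\int F_N\log F_N=\E\int\la f\log f\ra dx$. Next, take $\Psi(y,\alpha)=\varphi_\ep(\cdot-y)\,(1,v)\in L^2(\T)$, for which $B^2\le C\ep^{-n}$. We have $\U(\mu)=\Phi(\int\Psi\,d\mu)$, where $\Phi$ is a polynomial of degree two whose quadratic part $\Phi_2$ is bounded uniformly in $\ep$. Both $\Psi_l$ and $\Psi_{\rm all}$ are conditional expectations of $\Psi_{>l}$, the second one given $\mu^N$. The linear terms therefore cancel, and
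$$\E\,\Phi(\Psi_l)-\E\,\Phi(\Psi_{\rm all})=\E\,\Phi_2(\Psi_{>l}-\Psi_{\rm all})-\E\,\Phi_2(\Psi_{>l}-\Psi_l).$$
The average over $l$ of the right-hand side is $O(\eta)$.
\end{proof}

From now on, $[\psi]$, $\varrho$, $j$ and $\Pi$ without an index refer to $\mu^N$, and $u_\ep=u_{\mu^N}$. For bounded $\psi$, \eqref{samp} and \eqref{phi} give
$$\E\|[\psi]-[\psi]_f\|^2+\ep^2\,\E\|\nabla([\psi]-[\psi]_f)\|^2\le C_\psi\eta .$$
We also have $m|u_\ep-u_f|\le2|j-j_f|+2|j_f-mu_f|$. Since $\la\psi\M_u\ra$ is Lipschitz in $u$, Lemma \ref{lem:coer}(i) yields
\begin{equation}\label{emp}
\E\,\mathcal D_\psi\le C_\psi(\F_N+C_1\eta),\qquad\mathcal D_\psi:=\big\|[\psi]-\la\psi\M_{u_\ep}\ra\big\|^2+\ep^2\big\|\nabla[\psi]\big\|^2 .
\end{equation}

\subsection{Propagation of the free energy}

The law of \eqref{PCC} is exchangeable at all times. We apply the previous construction at each time, with the same index $l$ and jointly measurable versions of the densities.

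\begin{lemma}[Free energy inequality]\label{lem:ineq}
For every smooth $A:\overline Q\to\mathfrak{so}_n$,
$$\F_N(t)+2\gamma\int_0^t\E\int\big(\kappa\cdot Av-\tfrac12|Av|^2\big)\,d\mu^N\,ds\le\F_N(0)+c\int_0^t\E\,\mathcal R\,ds,$$
where
$$\mathcal R=\int_\T\Big(\Gamma_\ep j\cdot(\nabla\cdot\Pi)+\big(\Lambda-2(C_0+1)(\varrho-\rho)\big)\nabla\cdot j\Big)dx .$$
\end{lemma}

\begin{proof}
We alternate, with time step $\tau$, the deterministic flow obtained for $\gamma=0$ and the Ornstein--Uhlenbeck flow in the $K_i$.

The deterministic flow preserves the product of the Lebesgue and Liouville measures, hence the entropy relative to that product. Along it, $\F_N$ therefore varies like the expectation of $\frac12\int|\kappa|^2d\mu^N+\U(\mu^N)$. We have
\begin{equation}\label{cont}
\partial_t\varrho=-c\,\nabla\cdot j,\qquad\partial_tj=\ep^{-1}[\kappa]-c\,\nabla\cdot\Pi,\qquad\varphi_\ep*\Gamma_\ep j=J^\ep .
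\end{equation}
The kinetic energy has derivative $\ep^{-1}\int J^\ep\cdot\kappa\,d\mu^N$. The potential energy has derivative $-\ep^{-1}\int J^\ep\cdot\kappa\,d\mu^N+c\mathcal R$. So $\F_N'=c\,\E\mathcal R$ on these steps.

The Ornstein--Uhlenbeck step leaves $(X_i,V_i)_i$ unchanged. Let $H_K$ be the mean conditional entropy of $(K_i)_i$ given these variables, relative to the Gaussian law. By the Gaussian logarithmic Sobolev inequality \cite{Gro}, the step multiplies $H_K$ by at most $\exp(-2\gamma\tau)$. As in Lemma \ref{lem:coer}(iii), $\theta H_K/N\ge\E\int(\kappa\cdot Av-\frac12|Av|^2)\,d\mu^N$.

We sum over the steps and let $\tau\to0$, with $\ep$ and $N$ fixed. The coefficients are smooth and the second moments stay bounded, so the scheme converges in law to \eqref{PCC}. The functionals $\U$ and $\mathcal R$ are bounded and continuous, and the entropy is lower semicontinuous. The inequality follows.
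\end{proof}

The term $\mathcal R$ is the free energy produced by self-propulsion. It has no sign, but its leading part cancels.

\begin{lemma}[Production by self-propulsion]\label{lem:prod}
Let $\mathcal D=\mathcal D_1+\mathcal D_v+\mathcal D_{v\otimes v}$. Then $|\mathcal R|\le C(\mathcal D+\ep^2)/\ep$.
\end{lemma}

\begin{proof}
We write $\simeq$ for equality up to $C(\mathcal D+\ep^2)/\ep$. Note that $|j-mu_\ep|=\big||j|-m\big|$ and $\|j\|\le C+\sqrt{\mathcal D}$. The term of $\mathcal R$ containing $\varrho-\rho$ is $\simeq0$. Since $\|(\Gamma_\ep-1)j\|\le C\ep\|\nabla j\|$, we may replace $\Gamma_\ep j$ by $j$. By \eqref{mom} and the identity $(u_\ep\otimes u_\ep):\nabla j=u_\ep\cdot\nabla|j|$,
$$\int j\cdot(\nabla\cdot\Pi)\simeq-\int\nabla j:\Pi^{\rm eq}_{u_\ep}=-\int\beta\,u_\ep\cdot\nabla|j|\simeq-\int\frac\beta m\,j\cdot\nabla|j| .$$
The last expression equals
$$-\int\frac\beta m\,j\cdot\nabla m+\int(|j|-m)\,\nabla\cdot\Big(\frac\beta m\,j\Big)\simeq\int j\cdot\nabla\Lambda,$$
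by \eqref{GD}. This cancels $\int\Lambda\,\nabla\cdot j$.
\end{proof}

For odd $\omega$ we introduce the fluctuation $g_\ep(\omega)=\ep^{-1}[\omega]$, and we set $\sigma_\ep=g_\ep(S)$.

\begin{proposition}[Uniform bounds]\label{prop:bounds}
Assume \eqref{regime} and \eqref{init}. The following hold uniformly for $t\le T$.

\noindent(i) $\E\,\F(f)\le C\ep^2$, and $\E\,\mathcal D_\psi\le C_\psi\ep^2$ for bounded $\psi$.

\noindent(ii) There is a field $Y_\ep\ge0$ with $\E\|Y_\ep\|^2\le C$ such that, for all odd $\omega$ with $\omega/(1+|\kappa|)$ bounded,
$$|g_\ep(\omega)|\le\|\omega\|_M\,Y_\ep+\mathsf r_\ep(\omega),\qquad\E\|\mathsf r_\ep(\omega)\|_{L^1(\T)}\to0 .$$
\end{proposition}

\begin{proof}
By independence and \eqref{phi}, $\F_N(0)=\F(f^\ep_{\rm in})+O(1/(N\ep^n))$. Let $p=\la vf^\ep_{\rm in}\ra$. Using $\la f^\ep_{\rm in}\ra=\rho$ and the expression of $\log\M_{u_0}$, we find
\begin{multline}\label{F0}
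\F(f^\ep_{\rm in})=\theta\int\Ent(f^\ep_{\rm in}|\M_{u_0})-\frac12\|p-mu_0\|^2+\frac12\int p\cdot(p-\K_\ep*p)\\
+\int\Lambda\,(\rho-\varphi_\ep*\rho)+(C_0+1)\|\rho-\varphi_\ep*\rho\|^2 .
\end{multline}
By Pinsker's inequality, $\|p-mu_0\|\le C\ep$. Moreover $0\le1-\hat\K(\xi)\le\min(2,a|\xi|^2)$, $mu_0\in H^1$, and $\rho$ is smooth. Hence $\F_N(0)\le C\ep^2$.

Let $G=\F_N+C_1\eta+\ep^2$, which is positive. By Lemma \ref{lem:ineq} with $A=0$, $G$ is bounded on $[0,T]$ for fixed $\ep$ and $N$. Combining that lemma with Lemma \ref{lem:prod} and \eqref{emp}, we get
$$G(t)\le G(0)+C\,\frac c\ep\int_0^tG\,ds .$$
Since $c\le C\ep$, Gronwall's lemma gives $G\le C\ep^2$, and (i) follows.

For (ii), we use Lemma \ref{lem:coer}(ii) with $Y_\ep=C\sqrt{e_f}/\ep$ and $\mathsf r_\ep(\omega)=\ep^{-1}\big(C_\omega e_f+|[\omega]-[\omega]_f|\big)$. The same lemma gives $\E|K_1|^2=\E\int[\,|\kappa|^2]_f\,dx\le C$. Therefore, by \eqref{samp},
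$$\E\|[\omega]-[\omega]_f\|^2\le C_\omega\eta=o(\ep^2),$$
which proves (ii).
\end{proof}

\section{Compactness and the spin equation}\label{sec:spin}

We now extract limits and pass to the limit in the balance of spin.

\subsection{Compactness}\label{sub:comp}

By \eqref{cont} and Proposition \ref{prop:bounds}, $\E\|j\|_{W^{1,1}(Q)}\le C$, so $j$ is tight in $L^1(Q)$. Since $j-mu_\ep\to0$ in $L^2(Q)$ in probability and $mu_\ep$ is bounded, $j$ is tight in $L^2(Q)$. Also, $\E\|\sigma_\ep\|_{L^1(Q)}\le C$, and $L^1(Q)$ embeds compactly in $H^n(Q)'$.

The fields $J^\ep$ and $\mathcal S^\ep$ are the images of $j$ and $\sigma_\ep$ by the multiplier $(\hat\K/\hat\varphi)(\ep\xi)$. This is a convolution with a rescaled Schwartz function of integral one. As $H^n(Q)\subset C^{1/2}(\overline Q)$, it follows that
$$\|J^\ep-j\|\le C\ep\|\nabla j\|,\qquad\|\mathcal S^\ep-\sigma_\ep\|_{H^n(Q)'}\le C\ep^{1/2}\|\sigma_\ep\|_{L^1(Q)} .$$
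Thus $(J^\ep,\mathcal S^\ep)$ is tight, and it has the same limit laws as $(j,\sigma_\ep)$.

Choose a countable set $\mathcal C$ of even functions in $C_c^\infty(M)$ such that every even function in $C_c^\infty(M)$ is a $C^1$ limit of elements of $\mathcal C$ with supports in a fixed compact set. Let $\mathcal V$ be the rational span of the components of $\kappa$, $S$, $v\otimes S$, $\A_0\psi$ and $\nabla_\kappa\psi$, for $\psi\in\mathcal C$. All elements of $\mathcal V$ are odd. We use the test functions
$$\zeta=\vartheta(t)\exp(i\kk\cdot x),\qquad\kk\in2\pi\mathbb Z^n,$$
where $\vartheta$ is a rational polynomial with $\vartheta(T)=0$. Their span is dense among the test functions of \eqref{weak}. Note that $\int\zeta\,[\psi]\,dx=\hat\varphi(\ep\kk)\int\zeta\psi\,d\mu^N$, with $\hat\varphi(\ep\kk)\to1$.

Only countably many real random variables will be used. They are the space-time norms in Proposition \ref{prop:bounds}, the sampling errors of Lemma \ref{lem:cond}, and the martingales and initial terms associated with each $\zeta$. Each of them is tight or tends to zero in probability. Fix a subsequence along which $(J^\ep,\mathcal S^\ep)$ converges in law, and extract again so that the joint law with these variables converges. By Skorokhod's representation theorem and the transfer theorem \cite{Kal}, we can realize all the systems on one probability space so that this convergence is almost sure. We now fix a typical outcome.

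Then $j$ is bounded in $L^2(0,T;H^1)$ and converges in $L^2(Q)$ to $mu$, with $|u|=1$. It follows that $u_\ep\to u$ in $L^2(Q)$, and that $[\psi]\to\la\psi\M_u\ra$ in $L^2(Q)$ for each bounded $\psi$ used below. By Proposition \ref{prop:bounds}(ii), each $g_\ep(\omega)$ is uniformly integrable on $Q$. Along a further subsequence, which may depend on the outcome, $Y_\ep\rightharpoonup Y$ in $L^2(Q)$ and
\begin{equation}\label{glim}
g_\ep(\omega)\rightharpoonup g(\omega)\ \text{ in }L^1(Q),\qquad|g(\omega)|\le\|\omega\|_M\,Y\ \text{ a.e.},\qquad\omega\in\mathcal V .
\end{equation}
For bounded $\omega$ the convergence is also weak in $L^2(Q)$, by Proposition \ref{prop:bounds}(i) and $\la\omega\M_{u_\ep}\ra=0$. The limit of $\mathcal S^\ep$ is $\sigma=g(S)$, which belongs to $L^2(Q)$.

By the law of large numbers, $\int\zeta(0)\,j(0)\to\int\zeta(0)\,mu_0$. Passing to the limit in \eqref{cont}, we get $m\,\partial_tu=g(\kappa)\in L^2(Q)$. Hence $u\in H^1(Q)$ and $u(0)=u_0$.

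\subsection{The spin equation}

\begin{proposition}[Spin equation]\label{prop:spin}
The pair $(u,\sigma)$ satisfies \eqref{weak}.
\end{proposition}

\begin{proof}
By It\^o's formula and \eqref{Ah},
$$\frac1\ep\int\zeta(0)S\,d\mu^N_0+\int_0^T\!\!\int\Big(\frac1\ep(\partial_t\zeta-\gamma\zeta+c\,v\cdot\nabla\zeta)\,S+\frac1{\ep^2}\,\zeta\,J^\ep\wedge v\Big)d\mu^N\,dt$$
is the terminal value of a martingale, with variance $O(1/(N\ep^2))$. This tends to zero. The initial term also has variance $O(1/(N\ep^2))$, and it tends to $\int\zeta(0)\sigma_0$ by \eqref{init}. The terms linear in $S$ tend to $\int_Q(\partial_t\zeta-\gamma\zeta)\sigma$, because $g_\ep(v\otimes S)$ is bounded in $L^1(Q)$ and $c\to0$.

For the last term, we expand in Fourier series and symmetrize under $\xi\mapsto-\xi-\kk$. Since $\wedge$ is antisymmetric,
\begin{gather*}
\frac1{\ep^2}\int\exp(i\kk\cdot x)\,J^\ep\wedge v\,d\mu^N=\sum_\xi s_\ep(\xi)\;\hat j(\xi)\wedge\hat j(-\xi-\kk),\\
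s_\ep(\xi)=\frac{\hat\K(\ep\xi)-\hat\K(\ep(\xi+\kk))}{2\ep^2\,\hat\varphi(\ep\xi)\,\hat\varphi(\ep(\xi+\kk))}.
\end{gather*}
We have $|\nabla\hat\K(\xi)|\le C|\xi|(1+|\xi|)^{-2n-2}$. Hence $|s_\ep(\xi)|\le C_\kk(1+|\xi|)$, and $s_\ep(\xi)\to a(\kk\cdot\xi+\frac12|\kk|^2)$ for each $\xi$. These bilinear forms are therefore uniformly bounded on $H^{1/2}(\T)$ and converge pointwise. By interpolation, $j\to mu$ strongly in $L^2(0,T;H^{1/2})$. The term $\frac12|\kk|^2$ does not contribute, since $u\wedge u=0$. The limit of the last term is thus
$$-a\int_Q\partial_k\zeta\;\partial_k(mu)\wedge mu=-\int_Qb\,\partial_k\zeta\;\partial_ku\wedge u .\qedhere$$
\end{proof}

\section{The velocity equation}\label{sec:vel}

It remains to prove that $\chi\,\partial_tu=\sigma u$. This is not a conservation law, and it cannot be read from a local equilibrium, because the fluctuation $g$ is not determined by $(u,\sigma)$. The dynamics only determines $g$ on the range of the pendulum operator $\A_{mu}$. We show that this is enough.

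\subsection{Preliminary: the transverse spin}

For a unit vector $u$ and $w\perp u$, let
$$S_w=w\cdot Su=\kappa\cdot\big((v\cdot u)\,w-(v\cdot w)\,u\big).$$
The vector in parentheses is orthogonal to $v$. Thus \eqref{Ah} and \eqref{mom} give, for $w,w'\perp u$,
\begin{equation}\label{Sw}
\A_{mu}S_w=-m\,v\cdot w,\qquad\la S_wS_{w'}\M_u\ra=\theta\,(2\theta+\beta)\,w\cdot w'=\theta\chi\,w\cdot w' .
\end{equation}
The first identity shows that $S_w$ plays, for the Hamiltonian dynamics, the role of the generalized collision invariants of \cite{DM08,DDF}. The following lemma is proved in Appendix \ref{app:B}.

\begin{lemma}[The transverse spin averages out]\label{lem:pend}
Let $n\ge3$, $m>0$, $|u|=1$ and $w\perp u$. Then $S_w$ belongs to the closure in $L^2(d\alpha)$ of $\{\A_{mu}\psi:\psi\in C_c^\infty(M),\ \psi\text{ even}\}$.
\end{lemma}

This is the only place where the dimension matters in an essential way. The lemma is false for $n=2$, because the rotating orbits of the planar pendulum have a nonzero mean spin.

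\subsection{The closure relation}

\begin{proposition}[Velocity equation]\label{prop:vel}
We have $\chi\,\partial_tu=\sigma u$ almost everywhere.
\end{proposition}

\begin{proof}
{\em Step 1: the equation for $g$.} Let $\psi\in\mathcal C$, and take $\zeta$ with $\vartheta(0)=0$. By It\^o's formula,
$$\int_0^T\!\!\int\Big((\partial_t\zeta+c\,v\cdot\nabla\zeta)\,\psi+\gamma\zeta\,\mathcal L\psi+\frac\zeta\ep\big(\A_0\psi+J^\ep\cdot\nabla_\kappa\psi\big)\Big)d\mu^N\,dt$$
is the terminal value of a martingale, with variance $O(1/N)$. The term containing $c$ tends to zero. So does the term containing $\gamma$, because $\la(\mathcal L\psi)\M_u\ra=0$.

A Fourier expansion shows that the term containing $J^\ep$ equals $\int_Q\zeta\,\tilde j\cdot g_\ep(\nabla_\kappa\psi)$. Here $\tilde j$ is the image of $j$ by the multiplier
$$\frac{\hat\K(\ep\xi)}{\hat\varphi(\ep\xi)\,\hat\varphi(\ep(\xi+\kk))}.$$
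This symbol is uniformly bounded and tends to $1$ pointwise. Hence $\tilde j\to mu$ strongly in $L^2(Q)$, while $g_\ep(\nabla_\kappa\psi)$ converges weakly in $L^2(Q)$. In the limit,
$$g(\A_0\psi)+mu\cdot g(\nabla_\kappa\psi)=\partial_t\la\psi\M_u\ra=\frac m\theta\,\la\psi\,(v\cdot\partial_tu)\,\M_u\ra .$$
Since $u\in H^1(Q)$, this identity holds almost everywhere, simultaneously for all $\psi\in\mathcal C$.

\smallskip
{\em Step 2: pointwise identification.} Fix a typical point $(t,x)$. By \eqref{glim}, the map $\omega\mapsto g(\omega)(t,x)$ extends to a continuous linear form $g$ on the closure of $\mathcal V$ in $L^2(d\alpha)$. Let $w'=\partial_tu(t,x)$, which is orthogonal to $u$. The measure $\M_u\,d\alpha$ is invariant under the flow of $\A_{mu}$. By Step 1 and \eqref{Sw},
$$g(\A_{mu}\psi)=-\frac1\theta\,\la\psi\,(\A_{mu}S_{w'})\,\M_u\ra=\frac1\theta\,\la(\A_{mu}\psi)\,S_{w'}\,\M_u\ra .$$
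By density, this holds for every even $\psi\in C_c^\infty(M)$. Both sides are continuous functions of $\A_{mu}\psi\in L^2(d\alpha)$. By Lemma \ref{lem:pend}, we may therefore replace $\A_{mu}\psi$ by $S_w$, for any $w\perp u$. This gives
$$w\cdot\sigma u=g(S_w)=\theta^{-1}\la S_wS_{w'}\M_u\ra=\chi\,w\cdot\partial_tu .$$
Since $\sigma u$ and $\partial_tu$ are both orthogonal to $u$, the proposition follows.
\end{proof}

Section \ref{sub:comp} and Propositions \ref{prop:spin} and \ref{prop:vel} together prove Theorem \ref{thm:1}.

\section{Convergence to smooth solutions}\label{sec:smooth}

In this section we prove Theorem \ref{thm:2}. We first show that the limits satisfy an energy inequality, and then compare them with $U$. The pair $(U,\chi\Omega)$ is a smooth solution of \eqref{SW}. The data \eqref{prep} satisfy \eqref{init} with $\sigma_0=\chi\Omega(0)$. Let $(u,\sigma)$ be any limit given by Theorem \ref{thm:1}, and define
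$$\mathcal E(u,\sigma)=\int_\T\Big(\frac{|\sigma|^2}{4\chi}+\frac b2|\nabla u|^2\Big)dx,\qquad\mathcal E_0=\mathcal E(u_0,\sigma_0).$$

\subsection{The energy inequality}

\begin{lemma}[Energy inequality]\label{lem:energy}
For almost every $t\in(0,T)$,
$$\E\,\mathcal E(u,\sigma)(t)+\gamma\,\E\int_0^t\!\!\int_\T\big(\sigma:\Omega-\tfrac12\chi|\Omega|^2\big)\le\mathcal E_0 .$$
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:ineq} with $A=\ep\,\varphi_\ep*\Omega$, divide by $\ep^2$, and integrate against a continuous probability density $\vartheta(t)$. We examine the four terms in turn. We use that, for $A'\in\mathfrak{so}_n$,
\begin{equation}\label{tr}
\mathrm{Tr}(A'\Pi^{\rm eq}_uA'^T)=\theta|A'|^2+\beta|A'u|^2\le\tfrac12\chi|A'|^2,
\end{equation}
with equality when $A'=w\wedge u$.

{\em Production.} By Lemma \ref{lem:prod} and Proposition \ref{prop:bounds}, this term is $O(c/\ep)$, which tends to zero.

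{\em Initial term.} For the data \eqref{prep}, we have $p=mu_0$ and $\theta\,\Ent(f^\ep_{\rm in}|\M_{u_0})=\frac14\ep^2\chi|\Omega_0|^2$. Moreover $|\nabla(mu_0)|^2=m^2|\nabla u_0|^2+|\nabla m|^2$. So \eqref{F0} gives
$$\ep^{-2}\F_N(0)\to\mathcal E_0+\frac a2\|\nabla m\|^2+\frac{(n+1)\delta^2}2\int\nabla\Lambda\cdot\nabla\rho .$$

{\em Dissipation.} By Jensen's inequality,
$$2\ep^{-2}\int\big(\kappa\cdot Av-\tfrac12|Av|^2\big)d\mu^N\ge\int_\T\big(\sigma_\ep:\Omega-\mathrm{Tr}(\Omega\,\Pi\,\Omega^T)\big)dx .$$
By Proposition \ref{prop:bounds}, $\sigma_\ep$ is uniformly integrable with respect to the outcome and $(t,x)$ jointly, and $\E\|\Pi-\Pi^{\rm eq}_{u_\ep}\|^2\to0$. In view of \eqref{tr}, the lower limit of this term is at least the one in the statement.

{\em Free energy.} We have $\F_N\ge\E\,\F(f)-o(\ep^2)$. By \eqref{samp}, we may assume that $j_f-j$, $\Pi_f-\Pi$ and $\ep^{-1}[S]_f-\sigma_\ep$ tend to zero almost surely in $L^2(Q)$. In the first term of \eqref{split} we use Lemma \ref{lem:coer}(iii) with the matrix $\ep A'(t,x)$, where $A'$ is smooth. In the second we use \eqref{Gam} and Fatou's lemma in Fourier variables. Almost surely, this gives
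$$\liminf\ \ep^{-2}\int_0^T\vartheta\,\F(f)\,dt\ge\int_Q\vartheta\Big(\frac12\,\sigma:A'-\frac\chi4|A'|^2+\frac{a_\delta}2|\nabla(mu)|^2\Big).$$
The supremum over $A'$ turns the first two terms into $|\sigma|^2/4\chi$. We then take expectations, using Fatou's lemma.

The law of $(u,\sigma)$ does not depend on $\delta$, so we can let $\delta\to0$ in the resulting inequality. The terms $\frac a2\|\nabla m\|^2$ on the two sides cancel. Since $\vartheta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

Let $w=u-U$ and $\mathsf L=\nabla\cdot(b\nabla U)$. Equation \eqref{WM} reads $\chi(\partial_t\Omega+\gamma\Omega)=\mathsf L\wedge U$. We test \eqref{weak} with $\Omega$, and use $\partial_tu=\sigma u/\chi$ and $\partial_tU=\Omega U$. In the sense of distributions in time, with the given initial values,
\begin{align*}
\frac d{dt}\int\tfrac12\,\sigma:\Omega&=\int\Big(-\gamma\,\sigma:\Omega-b\,\partial_ku\cdot(\partial_k\Omega)u+\mathsf L\cdot\frac\sigma\chi U\Big),\\
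\frac d{dt}\int b\,\nabla u:\nabla U&=\int\Big(-\mathsf L\cdot\frac\sigma\chi u+b\,\partial_ku\cdot(\partial_k\Omega)U+b\,\partial_ku\cdot\Omega\,\partial_kU\Big).
\end{align*}
Since $\Omega$ is antisymmetric, we may replace $\partial_ku$ by $\partial_kw$ in the last term. After an integration by parts, that term equals $\int\big(\mathsf L\cdot\Omega w+b\,\partial_kU\cdot(\partial_k\Omega)w\big)$. Hence $X=\int(\frac12\sigma:\Omega+b\nabla u:\nabla U)$ satisfies $X(0)=2\mathcal E_0$ and
$$X'=-\gamma\int\sigma:\Omega-I,\qquad I=\int\Big(\mathsf L\cdot\Big(\frac\sigma\chi-\Omega\Big)w+b\,\partial_kw\cdot(\partial_k\Omega)w\Big).$$
The same computation with $(u,\sigma)=(U,\chi\Omega)$ gives $\mathcal E(U,\chi\Omega)(t)=\mathcal E_0-\frac\gamma2\int_0^t\!\int\chi|\Omega|^2$. Now
$$\mathcal E(w,\sigma-\chi\Omega)=\mathcal E(u,\sigma)+\mathcal E(U,\chi\Omega)-X .$$
When we insert Lemma \ref{lem:energy}, all the terms containing $\gamma$ cancel. We are left with
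$$\E\,\mathcal E(w,\sigma-\chi\Omega)(t)\le\E\int_0^tI\,ds\qquad\text{for a.e. }t .$$
The term $I$ is quadratic in $(w,\nabla w,\sigma-\chi\Omega)$. Moreover $\partial_tw=(\sigma/\chi-\Omega)u+\Omega w$ and $w(0)=0$. So the integrable function $G=\E\big(\mathcal E(w,\sigma-\chi\Omega)+\|w\|^2\big)$ satisfies $G(t)\le C\int_0^tG$, and it vanishes.

Every limit law is therefore the Dirac mass at $(mU,\chi\Omega)$. Together with tightness, this gives convergence in probability of the whole sequence. \qed

\section{Conclusion and perspectives}\label{sec:concl}

We have derived the turning waves of a flock from the curvature-control particle system, throughout the ordered phase and without restriction on the amplitude or the time. The particle model did not have to be modified. The averaged curvature survives in the limit when the damping is weak, and is lost under the strong damping of \cite{DDF}.

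Several questions remain. When $c\gg\ep$, the density is expected to leave an $O(\ep)$ neighborhood of $\rho$, and our Gronwall estimate fails. New ideas are needed to reach models with convection such as those of \cite{YM,BBC}. Normalized alignment does not derive from a pair energy and is not covered. In dimension two the rotating agents do not follow the wave, which suggests a two-fluid limit. Finally, a quantitative form of Lemma \ref{lem:pend} would be a first step towards a rate of convergence.

\appendix

\section{Proof of Lemma \ref{lem:pinsker}}\label{app:A}

The case $\varrho=0$ is clear, since $m\le\rho$. Otherwise, write $|j|/\varrho=c_1(s)$ with $s\ge0$, and let $s_*=m/\theta$. Among probability densities with a given flux, the von Mises density minimizes the entropy. Hence
$$\Ent(f|\M_u)\ge\varrho\,D_1(s),\qquad D_1(s)=(s-s_*)\,c_1(s)-\log Z(s)+\log Z(s_*).$$
Let $D_2(s)=\frac\rho2(c_1(s)-c_1(s_*))^2$. Both functions vanish at $s_*$. Moreover $D_1'=(s-s_*)c_1'$, and since $\rho\,c_1(s_*)=\theta s_*$,
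$$\theta D_1'-D_2'=s\,\big(\theta-\rho\,r(s)\big)\,c_1'(s).$$
By Lemma \ref{lem:order}, for $s>0$ the right-hand side has the sign of $s-s_*$, with a simple zero at $s_*$. So the ratio $D_2/(\theta D_1)$ extends continuously to $s=s_*$ and is smaller than $1$ on $[0,\infty)$. It tends to $0$ as $s\to\infty$, because $D_1(s)$ is the relative entropy of a law which concentrates at a point. All this holds uniformly for $\rho$ in a compact subset of $(n\theta,\infty)$. Therefore $D_2\le q_0\theta D_1$ for some $q_0<1$ independent of $x$.

Since $0\le c_1\le1$, and $\sqrt{\varrho\rho}$ lies between $\varrho$ and $\rho$,
$$\big||j|-m\big|=|\varrho\,c_1(s)-\rho\,c_1(s_*)|\le\sqrt{\varrho\rho}\;|c_1(s)-c_1(s_*)|+|\varrho-\rho| .$$
For any $\tau>0$, it follows that
$$\tfrac12(|j|-m)^2\le(1+\tau)\,\varrho D_2+C_\tau(\varrho-\rho)^2\le(1+\tau)\,q_0\,\theta\,\Ent(f|\M_u)+C_\tau(\varrho-\rho)^2 .$$
We choose $\tau$ so that $q=(1+\tau)q_0<1$. \qed

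\section{Proof of Lemma \ref{lem:pend}}\label{app:B}

Let $\mathsf T_t$ be the flow of $\A_{mu}$, and let $\mathbf H=\mathbf H_{mu}$. The argument uses the classical reduction of the spherical pendulum.

\subsection{The time average of the transverse spin}

We claim that $\frac1\tau\int_0^\tau S_w\circ\mathsf T_t\,dt\to0$ almost everywhere as $\tau\to\infty$.

Write $v=zu+y$ with $y\perp u$. Then $Su=z\dot y-\dot zy$ and $\ddot y=-(|\kappa|^2+mz)\,y$. This is a central force, so $y$ stays in a fixed plane and its angular momentum $\ell\ge0$ is constant. If $\ell>0$, the polar angle $\phi$ of $y$ and the height $z$ satisfy
$$\dot\phi=\frac\ell{1-z^2},\qquad\dot z^2=P(z):=2(\mathbf H+mz)(1-z^2)-\ell^2 .$$
For $v\ne\pm u$, split $\kappa$ into a scalar component $\kappa_\parallel$ along the meridian and a remainder $\kappa_T$. Then
$$\mathbf H=\tfrac12(\kappa_\parallel^2+|\kappa_T|^2)-mz,\qquad\ell^2=(1-z^2)|\kappa_T|^2 .$$
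Because $n\ge3$, the law of $(\mathbf H,\ell)$ under $d\alpha$ is absolutely continuous. It is carried by the connected open set
$$\mathcal O=\Big\{(\mathbf H,\ell):\ \mathbf H>-m,\quad\ell>0,\quad\ell^2<\max_{|z|\le1}2(\mathbf H+mz)(1-z^2)\Big\}.$$
On $\mathcal O$, the cubic $P$ has three simple roots $z_3<-1<z_-<z_+<1$. So $z$ is periodic, and during one period $\phi$ increases by
$$W=2\int_{z_-}^{z_+}\frac{\ell\,dz}{(1-z^2)\sqrt{P(z)}}=\int_0^{2\pi}\frac{\ell\,ds}{(1-z_s^2)\sqrt{2m(z_s-z_3)}},$$
where $z_s=\frac12(z_++z_-)+\frac12(z_+-z_-)\sin s$. The second form shows that $W$ is real analytic on $\mathcal O$.

Let $z_\pm$ merge at a point $z_0\in(0,1)$. In the limit $P(z_0)=P'(z_0)=0$, which gives
$$\ell^2=\frac{m(1-z_0^2)^2}{z_0},\qquad2m(z_0-z_3)=-\tfrac12P''(z_0)=\frac{m(1+3z_0^2)}{z_0}.$$
Hence $W\to2\pi(1+3z_0^2)^{-1/2}$, and $W$ is not constant. By analyticity, $W\notin2\pi\mathbb Z$ for almost every initial point.

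After each period of $z$, the vector $Su=z\dot y-\dot zy$ is rotated by the angle $W$ in the plane of $y$. If $W\notin2\pi\mathbb Z$, the partial sums of the powers of this rotation are bounded. So $\int_0^\tau Su\,dt$ stays bounded, which proves the claim.

\subsection{Approximate solutions of $\A_{mu}\psi=S_w$}

Let $\Theta\in C_c^\infty(\mathbb R)$ and $F=\Theta(\mathbf H)S_w$. The sublevel sets of $\mathbf H$ are compact and invariant. Thus
$$\psi_\tau=-\int_0^\tau\Big(1-\frac t\tau\Big)F\circ\mathsf T_t\,dt$$
belongs to $C_c^\infty(M)$, and
$$\A_{mu}\psi_\tau=F-\frac1\tau\int_0^\tau F\circ\mathsf T_t\,dt .$$
By the claim and dominated convergence, $\A_{mu}\psi_\tau\to F$ in $L^2(d\alpha)$. The function $F$ is odd, $\A_{mu}$ exchanges parities, and taking the odd part is a contraction of $L^2(d\alpha)$. So the convergence persists when $\psi_\tau$ is replaced by its even part. Finally, $F\to S_w$ in $L^2(d\alpha)$ as $\Theta$ increases to $1$. \qed

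\end{document}
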